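\documentclass[11pt]{article}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\B}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\fc}{\mathfrak c}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\Ex}{\mathbb E}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\avg}{avg}

\title{\sc Which complemented subspaces force $\B(E)$ to be non-amenable?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
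\maketitle

\begin{abstract}
We prove that $\B(E)$ is non-amenable for every separable Banach space $E$ with a complemented copy of $\ell_1$. The same holds when $E$ is an infinite-dimensional non-commutative $L_p$-space ($1\le p\le\infty$, $p\ne2$) or an infinite-dimensional separable ${\rm C}^*$-algebra. No approximation property is assumed, and approximate amenability fails too.

The first result is sharp in two ways. It extends to all densities below the continuum, but every Banach space $X$ is complemented in some $E$ with $\B(E)$ amenable, and $E$ can have density continuum if $X$ is separable. Moreover, a space with an unconditional basis is complemented in a \emph{separable} $E$ with $\B(E)$ amenable if and only if it does not contain $\ell_1$.

\bigskip\noindent
Keywords: amenable Banach algebras, approximate amenability, complemented subspaces, expanders, non-commutative $L_p$-spaces.

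\bigskip\noindent
MSC 2020: 46H20, 47L10 (primary); 46B03, 46B28, 46L52 (secondary)
\end{abstract}

\section{Introduction}

All Banach spaces and algebras in this paper are complex.

In the memoir that introduced amenable Banach algebras \cite{BEJ}, B. E. Johnson asked whether $\B(E)$ can be amenable when $E$ is infinite-dimensional. It can: the space of S. A. Argyros and R. Haydon \cite{AH}, on which every operator is scalar-plus-compact, is an example. For the familiar spaces, all results have gone the other way. The Hilbertian case follows from the theory of nuclear ${\rm C}^*$-algebras. C. J. Read settled $\ell_1$ \cite{Read}, and his argument was reworked by G. Pisier \cite{Pis} and then by N. Ozawa \cite{Oz1}, whose version also covers $c_0$ and $\ell_\infty$. V. Runde \cite{Run1}, building on work with M. Daws \cite{DR}, dealt with $\ell_p$ and $L_p$ for $1<p<\infty$. The case of $L_1$ is in E. Aldabbas's thesis \cite{Ald}. Y. Choi \cite{Choi} gave a short proof for $L_1$ which also excludes approximate amenability, and noted that the same obstruction applies to the trace class.

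The general problem, Question 1 of the survey \cite{Run2}, is to decide which spaces $E$ have $\B(E)$ amenable. Most spaces met in analysis contain a complemented copy of $c_0$ or of some $\ell_p$, so one would like to know whether this alone is an obstruction. It is not a formal consequence of the results above, since amenability need not pass from an algebra $A$ to a corner $eAe$. The preprint \cite{DN} announces criteria of this type, with applications to Schatten classes and other spaces, but its main criterion is incorrect (see Remark~\ref{r:DN}).

Our first result is that, among separable spaces, a complemented copy of $\ell_1$ is always an obstruction. We write $\fc$ for the cardinality of the continuum.

\begin{thm}\label{t:l1}
Let $E$ be a Banach space containing a complemented copy of $\ell_1$. If $E$ is separable, or more generally has density less than $\fc$, then $\B(E)$ is not approximately amenable. The same conclusion holds in any density if $E$ has the bounded compact approximation property.
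\end{thm}

For the other exponents we use the structure of the ambient space. This gives the non-commutative version of the theorems of Read, Ozawa and Runde.

\begin{thm}\label{t:nc}
Let $E=L_p(\cM)$, where $\cM$ is an infinite-dimensional von Neumann algebra and $p\in[1,\infty]\setminus\{2\}$, or let $E$ be an infinite-dimensional separable ${\rm C}^*$-algebra. Then $\B(E)$ is not approximately amenable.
\end{thm}

Together with the Hilbertian case, this shows that $\B(E)$ is non-amenable for every infinite-dimensional non-commutative $L_p$-space. In particular this holds for all Schatten classes and for $E=\B(\ell_2)$. The failure of approximate amenability appears to be new even for $E=\ell_p$ with $1<p<\infty$, $p\ne 2$.

Perhaps surprisingly, some restriction on the ambient space is unavoidable in both theorems.

\begin{thm}\label{t:univ}
Let $X$ be a Banach space.
\begin{enumerate}
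\item[(a)] $X$ is isometric to a $1$-complemented subspace of a Banach space $E$ for which $\B(E)$ is amenable. If $X$ is separable, $E$ can be chosen with density $\fc$.
\item[(b)] If $X^*$ is separable and has the approximation property, then $X$ is isomorphic to a complemented subspace of a separable space $E$ for which $\B(E)$ is amenable.
\end{enumerate}
\end{thm}

Thus the bound on the density in Theorem~\ref{t:l1} is exact. The nearest earlier result that we know of is in \cite{AFH}, where separable uniformly convex spaces are embedded in spaces of Argyros--Haydon type; infinite-dimensional copies obtained in that way are never complemented.

By a theorem of James \cite[\S3.3]{AK}, an unconditional basis is shrinking unless its span contains a complemented copy of $\ell_1$. Theorems \ref{t:l1} and \ref{t:univ}(b) therefore combine to give the following characterization.

\begin{cor}\label{c:iff}
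A Banach space with an unconditional basis is isomorphic to a complemented subspace of a separable space $E$ with $\B(E)$ amenable if and only if it contains no copy of $\ell_1$.
\end{cor}

Theorems \ref{t:l1}, \ref{t:nc} and \ref{t:univ} are proved in Sections \ref{s:l1}, \ref{s:nc} and \ref{s:renorm} respectively. One Banach space construction, needed only for Theorem~\ref{t:univ}(b), is deferred to the appendix.

\section{Background and preliminaries}

\subsection{Notation and conventions}

Operators are bounded and linear, and subspaces are closed. We write $\ell_q^M(X)$ for the $\ell_q$-sum of $M$ copies of $X$, and $p'$ for the exponent conjugate to $p$. The symbol $\avg$ denotes an average over a finite set, and $\Ex_\sigma$ an average over all choices of signs $\sigma_i=\pm1$.

We say that $X$ \emph{factors through $E$ with constant $C$} if there are operators $\iota:X\to E$ and $\rho:E\to X$ with $\rho\iota=I_X$ and $\norm\iota\norm\rho\le C$. Such a factorization exists exactly when $X$ is isomorphic to a complemented subspace of $E$. The space $E$ has the \emph{bounded compact approximation property} if $I_E$ is the strong limit of a bounded net of compact operators.

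\subsection{Amenability and approximate amenability}

\begin{dfn}
Let $A$ be a unital Banach algebra, with multiplication map $\pi:A\widehat\otimes A\to A$. A net $(d_\lambda)$ in $A\widehat\otimes A$ is an \emph{approximate diagonal} if $\pi(d_\lambda)\to1$ and $a\cdot d_\lambda-d_\lambda\cdot a\to0$ for all $a\in A$. The algebra is \emph{amenable} if it has a bounded approximate diagonal. It is \emph{approximately amenable} if its forced unitization $A^\#$ has an approximate diagonal, bounded or not.
\end{dfn}

See \cite{Choi} for references to the original, equivalent definitions. Amenability implies approximate amenability. If $A$ is unital and approximately amenable, the natural homomorphism $A^\#\to A$ yields an approximate diagonal for $A$ itself.

For Banach spaces $X$ and $F$, let
\[ \cD(X,F)=\B(F,X)\otimes\B(X,F) \]
be the \emph{algebraic} tensor product, equipped with the projective norm. For $T\in\B(X)$ we put $T\cdot(a\otimes b)=Ta\otimes b$ and $(a\otimes b)\cdot T=a\otimes bT$. We also put $\pi(a\otimes b)=ab\in\B(X)$.

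\begin{lem}\label{l:corner}
Suppose that $\B(E)$ is approximately amenable and that $X$ factors through $E$. Given $T_1,\dots,T_k\in\B(X)$ and $\eps>0$, there is $d\in\cD(X,E)$ with $\pi(d)=I_X$ and $\norm{T_l\cdot d-d\cdot T_l}<\eps$ for all $l$.
\end{lem}

\begin{proof}
Take an approximate diagonal $(d_\lambda)$ for $\B(E)$; by density we may assume that it consists of finite tensors. The bounded map $\Theta(a\otimes b)=\rho a\otimes b\iota$ satisfies
\[ T\cdot\Theta(d_\lambda)-\Theta(d_\lambda)\cdot T=\Theta(\iota T\rho\cdot d_\lambda-d_\lambda\cdot\iota T\rho)\to0 \qquad(T\in\B(X)), \]
and $e_\lambda:=I_X-\pi\Theta(d_\lambda)\to0$. Take $d=\Theta(d_\lambda)+e_\lambda\rho\otimes\iota$ for large $\lambda$.
\end{proof}

\subsection{A family of expanders}

Following Ozawa \cite{Oz1}, we use finite quotients of $G={\rm SL}_3(\mathbb Z)$. Let $\mathbb P$ be the set of odd primes, and put
\[ \Om_n=\mathbb F_n^3\setminus\{0\}\quad(n\in\mathbb P),\qquad \Om=\bigsqcup_{n\in\mathbb P}\Om_n. \]
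Each $|\Om_n|$ is even, and $G$ acts transitively on $\Om_n$. For $l\ne n$ the diagonal action on $\Om_l\times\Om_n$ is also transitive, since $G$ maps onto ${\rm SL}_3(\mathbb F_l)\times{\rm SL}_3(\mathbb F_n)$. We identify $s\in G$ with the permutation operator on $\ell_p(\Om)$ or $c_0(\Om)$ that sends $\delta_\omega$ to $\delta_{s\omega}$.

\begin{lem}\label{l:poincare}
There are a finite set $S\subset G$ and a constant $K$ such that the following holds for every finite transitive $G$-set $Y$. If $h$ is a function on $Y$ with mean $\bar h$, then
\begin{align}
\sum_{y}\norm{h(y)-\bar h}^2&\le K\sum_{s\in S}\sum_y\norm{h(sy)-h(y)}^2 &&\text{if $h$ is Hilbert space valued,}\label{e:P2}\\
\sum_{y}|h(y)-\bar h|&\le K\sum_{s\in S}\sum_y|h(sy)-h(y)| &&\text{if $h$ is scalar valued.}\label{e:P1}
\end{align}
\end{lem}

\begin{proof}
This is standard. Since $G$ has property (T) \cite{BHV}, there are a finite set $S$ and a constant $K_0$ such that $\norm\xi^2\le K_0\sum_{s\in S}\norm{s\xi-\xi}^2$ in every unitary representation without non-zero invariant vectors. Applied to the functions of mean zero, this gives \eqref{e:P2} with constant $K_0$. An indicator function satisfies $\sum|h-\bar h|=2\sum|h-\bar h|^2$, and hence satisfies \eqref{e:P1} with constant $2K_0$. Integration over level sets extends this to real $h$. So $K=4K_0$ works in general.
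\end{proof}

\section{The key operators on $\ell_1$}\label{s:l1}

Fix a point $o\in\Om$ and a function $\phi:\Om\to\{\pm1\}$ with mean zero on each $\Om_n$. Regard $\phi$ as a functional on $\ell_1(\Om)$, and define a rank-one operator by
\[ T_0\xi=\phi(\xi)\delta_o. \]
Let $P_n$ be the coordinate projection of $\ell_1(\Om)$ onto $\ell_1(\Om_n)$. For $\alpha\subseteq\mathbb P$, let $P_\alpha$ be the coordinate projection onto $\ell_1(\bigsqcup_{n\in\alpha}\Om_n)$. Put $\eps_0=(4+K|S|)^{-1}$.

The purpose of $T_0$ is to carry information from the single vector $\delta_o$ to every block $\Om_n$.

\begin{prop}\label{p:rigid}
Let $R\in\B(\ell_1(\Om))$. Suppose that $\norm{R\delta_o-\delta_o}\le\eps_0$, and that $\norm{TR-RT}\le\eps_0$ for all $T\in S\cup\{T_0\}$. Then $\norm{P_nRP_n}>\eps_0$ for every $n\in\mathbb P$.
\end{prop}

\begin{proof}
Suppose that $\norm{P_nRP_n}\le\eps_0$, and put $R'=(I-P_n)RP_n$. The identity
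\[ (T_0R-RT_0)\delta_\omega=\phi(R\delta_\omega)\delta_o-\phi(\omega)R\delta_o \]
gives $|\phi(R\delta_\omega)-\phi(\omega)|\le2\eps_0$, and therefore
\begin{equation}\label{e:sign}
|\phi(R'\delta_\omega)-\phi(\omega)|\le3\eps_0\qquad(\omega\in\Om_n).
\end{equation}

Define $h(\omega',\omega)=(R'\delta_\omega)(\omega')$ on $(\Om\setminus\Om_n)\times\Om_n$. Since $P_n$ commutes with $G$, we have $\norm{s^{-1}R's-R'}\le\eps_0$ for $s\in S$. Hence
\[ \sum_{\omega',\omega}|h(s\omega',s\omega)-h(\omega',\omega)|\le\eps_0|\Om_n|. \]
The $G$-orbits in the domain of $h$ are the sets $\Om_l\times\Om_n$ with $l\neq n$. So averaging $h$ over each orbit produces a summable function of $\omega'$ alone, which we regard as a vector $\xi\in\ell_1(\Om)$. Applying \eqref{e:P1} on each orbit and summing over $l$, we obtain
\[ \avg_{\omega\in\Om_n}\norm{R'\delta_\omega-\xi}\le K|S|\eps_0. \]
With \eqref{e:sign}, this gives $\avg_{\omega\in\Om_n}|\phi(\omega)-\phi(\xi)|\le(3+K|S|)\eps_0<1$. But the left-hand side equals $\frac12(|1-\phi(\xi)|+|1+\phi(\xi)|)\ge1$, a contradiction.
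\end{proof}

If $E$ has enough compact operators, one can contradict Proposition~\ref{p:rigid} by averaging one of them against a diagonal. In general we shall instead pair the left half of one diagonal with the right half of another. Playing an uncountable family against separability is an idea familiar from the non-universality theorems of \cite{JS} and \cite{Oz2}.

\begin{prop}\label{p:intertwine}
Suppose that $E$ has density less than $\fc$, that $\B(E)$ is approximately amenable, and that $X$ factors through $E$. Let $(T_1^\alpha,\dots,T_k^\alpha)$ be $k$-tuples in $\B(X)$, indexed by a set of cardinality $\fc$. Given $x_0\in X$ and $\eps>0$, there are indices $\alpha\ne\beta$ and an operator $R\in\B(X)$ such that
\[ \norm{Rx_0-x_0}<\eps\quad\text{and}\quad\norm{T_l^\alpha R-RT_l^\beta}<\eps\quad(1\le l\le k). \]
\end{prop}

\begin{proof}
By Lemma~\ref{l:corner} and the definition of the projective norm, for each $\alpha$ there are an integer $N=N(\alpha)$ and operators $a_i^\alpha,A_{li}^\alpha:E\to X$ and $b_i^\alpha,B_{li}^\alpha:X\to E$, where $1\le i\le N$, such that $\sum_ia_i^\alpha b_i^\alpha=I_X$ and, for each $l$,
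\begin{equation}\label{e:relation}
\sum_i\bigl(T_l^\alpha a_i^\alpha\otimes b_i^\alpha-a_i^\alpha\otimes b_i^\alpha T_l^\alpha-A_{li}^\alpha\otimes B_{li}^\alpha\bigr)=0,
\qquad \sum_i\norm{A_{li}^\alpha}\norm{B_{li}^\alpha}<\eps.
\end{equation}
List the $L=(2k+1)N$ operators $b_i^\alpha$, $b_i^\alpha T_l^\alpha$, $B_{li}^\alpha$ as $w_1^\alpha,\dots,w_L^\alpha$, in an order that depends only on $N$. Define a seminorm on $\mathbb C^L$ by $\nu_\alpha(z)=\norm{\sum_tz_tw_t^\alpha}$. Writing $\Sigma_N$ for the Euclidean unit sphere of $\mathbb C^L$, associate to $\alpha$ the point
\[ (\nu_\alpha,\ b_1^\alpha x_0,\dots,b_N^\alpha x_0)\in C(\Sigma_N)\times E^N. \]
The disjoint union over $N$ of these spaces is metrizable and has density less than $\fc$, so it has no discrete subset of cardinality $\fc$. Hence there are an index $\alpha$ and a sequence of indices $\beta(m)\ne\alpha$, possibly constant, such that $N(\beta(m))=N(\alpha)$, $\nu_{\beta(m)}\to\nu_\alpha$ pointwise, and $b_i^{\beta(m)}x_0\to b_i^\alpha x_0$ for all $i$.

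We claim that, for any $u_1,\dots,u_L\in\B(E,X)$,
\begin{equation}\label{e:swap}
\sum_tu_t\otimes w_t^\alpha=0\quad\Longrightarrow\quad\Bigl\lVert\sum_tu_tw_t^{\beta(m)}\Bigr\rVert\to0.
\end{equation}
Indeed, take a basis $(e_j)$ of the span of the $u_t$, and write $u_t=\sum_jz^j_te_j$. The hypothesis says that $\nu_\alpha(z^j)=0$ for each $j$. The norm in \eqref{e:swap} is at most $\sum_j\norm{e_j}\nu_{\beta(m)}(z^j)$, which tends to zero.

Put $R_m=\sum_ia_i^\alpha b_i^{\beta(m)}$. Then $R_mx_0\to x_0$. Applying \eqref{e:swap} to \eqref{e:relation} gives
\[ \Bigl\lVert T_l^\alpha R_m-R_mT_l^{\beta(m)}-\sum_iA_{li}^\alpha B_{li}^{\beta(m)}\Bigr\rVert\to0. \]
Convergence of the seminorms also gives $\norm{B_{li}^{\beta(m)}}\to\norm{B_{li}^\alpha}$. So $R=R_m$ and $\beta=\beta(m)$ have the required properties for large $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:l1}]
Assume that $\B(E)$ is approximately amenable, and let $X=\ell_1(\Om)$.

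Suppose first that $E$ has density less than $\fc$. For each $\alpha\subseteq\mathbb P$, form the tuple consisting of the elements of $S$, the operator $T_0$ and the projection $P_\alpha$. Proposition~\ref{p:intertwine} supplies sets $\alpha\ne\beta$ and an operator $R$ which satisfies the hypotheses of Proposition~\ref{p:rigid} and has $\norm{P_\alpha R-RP_\beta}<\eps_0$. If $n$ lies in exactly one of $\alpha$ and $\beta$, then
\[ P_nRP_n=\pm P_n(P_\alpha R-RP_\beta)P_n \]
has norm less than $\eps_0$. This contradicts Proposition~\ref{p:rigid}.

Now suppose that $I_E$ is a strong limit of compact operators of norm at most $C$. We average as in the appendix of \cite{Choi}. Take $d=\sum_ia_i\otimes b_i$ from Lemma~\ref{l:corner}, for the set $S\cup\{T_0\}$ and $\eps=\eps_0/C$. Choose a compact $f\in\B(E)$ with $\norm f\le C$ such that $R=\sum_ia_ifb_i$ satisfies $\norm{R\delta_o-\delta_o}\le\eps_0$. The map $a\otimes b\mapsto afb$ has norm at most $C$, so $R$ satisfies the hypotheses of Proposition~\ref{p:rigid}. But $R$ is compact, so $\norm{P_nR}\to0$, and we again have a contradiction.
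\end{proof}

\section{Non-commutative $L_p$-spaces}\label{s:nc}

We use Haagerup's spaces $L_p(\cM)$, $0<p\le\infty$. Thus $L_\infty(\cM)=\cM$, the space $L_2(\cM)$ is a Hilbert space, and $L_1(\cM)\cong\cM_*$ carries a contractive functional $\tr$ with $\tr(xy)=\tr(yx)$ for $x\in L_p(\cM)$ and $y\in L_{p'}(\cM)$. For $1\le p<\infty$ this pairing identifies $L_p(\cM)^*$ with $L_{p'}(\cM)$. We need two further facts.
\begin{itemize}
\item[--] H\"older's inequality holds for all exponents in $(0,\infty]$, and $\norm{\cdot}_r^r$ is subadditive when $0<r\le1$ \cite[Theorem 4.9]{FK}.
\item[--] The Mazur map $\mu$, given in terms of the polar decomposition by $u|h|\mapsto u|h|^{1/2}$, is a uniform homeomorphism from the unit sphere of $L_1(\cM)$ onto that of $L_2(\cM)$ \cite{Ric}.
\end{itemize}
The non-commutative Mazur map was first brought into this subject in \cite{Oz1}.

\begin{thm}\label{t:general}
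Let $p\in[1,\infty]\setminus\{2\}$. Suppose that there are operators $j:E\to L_p(\cM)$ and $j':E^*\to L_{p'}(\cM)$ with
\[ \tr\bigl(j(x)j'(f)\bigr)=f(x)\qquad(x\in E,\ f\in E^*). \]
Suppose also that $E$ contains a complemented copy of $\ell_p$, or that $p=\infty$ and $E$ contains a complemented copy of $c_0$. Then $\B(E)$ is not approximately amenable.
\end{thm}

\begin{proof}
Assume otherwise, and let $X$ be $\ell_p(\Om)$ or $c_0(\Om)$ as appropriate, with coordinate functionals $\delta_\omega^*$. Choose $\eta>0$, and then $\eps>0$, so that unit vectors $g,g'\in L_1(\cM)$ satisfy
\begin{align}
\norm{\mu(g)-\mu(g')}_2\le\eta\ &\Longrightarrow\ \norm{g-g'}_1\le\tfrac12,\label{e:m1}\\
\norm{g-g'}_1\le2\norm j\norm{j'}\eps\ &\Longrightarrow\ \norm{\mu(g)-\mu(g')}_2^2\le\eta^2/(8K|S|).\label{e:m2}
\end{align}
Take $d=\sum_{i=1}^Na_i\otimes b_i$ from Lemma~\ref{l:corner}, for the set $S$ and this $\eps$.

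If $p>2$, put $y_{i\omega}=j(b_i\delta_\omega)$ and $z_{i\omega}=j'(a_i^*\delta_\omega^*)$. If $p<2$, interchange these two definitions. Let $q=\max(p,p')>2$. In either case there is a constant $C$, independent of $n$ and $\omega$, such that
\begin{equation}\label{e:upper}
\norm{z_{i\omega}}_{q'}\le C\quad\text{and}\quad\Bigl\lVert\sum_{\omega\in\Om_n}\sigma_\omega y_{i\omega}\Bigr\rVert_q\le C|\Om_n|^{1/q}\quad\text{for all signs $\sigma_\omega$.}
\end{equation}
Define $h_\omega=\sum_iy_{i\omega}z_{i\omega}\in L_1(\cM)$. Since $\pi(d)=I_X$ we have $\tr h_\omega=1$, and so $\norm{h_\omega}_1\ge1$. Put $g_\omega=h_\omega/\norm{h_\omega}_1$.

We first show that many of the $g_\omega$ are close together. Fix $s\in S$ and $\omega\in\Om$, and consider the map $a\otimes b\mapsto j(b\delta_\omega)\,j'(a^*\delta^*_{s\omega})$, with the factors reversed if $p<2$. It sends $s\cdot d$ to $h_\omega$ and $d\cdot s$ to $h_{s\omega}$. Therefore $\norm{h_{s\omega}-h_\omega}_1\le\norm j\norm{j'}\eps$, whence $\norm{g_{s\omega}-g_\omega}_1\le2\norm j\norm{j'}\eps$.

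Now fix $n\in\mathbb P$. By \eqref{e:m2} and \eqref{e:P2}, the vectors $\mu(g_\omega)$, $\omega\in\Om_n$, have mean square distance at most $\eta^2/8$ from their mean. So at least half of them lie within $\eta/2$ of the mean. By \eqref{e:m1}, there is a unit vector $g\in L_1(\cM)$ such that
\begin{equation}\label{e:cluster}
\norm{g_\omega-g}_1\le\tfrac12\quad\text{for at least half of the points $\omega\in\Om_n$.}
\end{equation}

Put $\gamma=\frac12-\frac1q>0$ and $r=(1+\gamma)^{-1}$. Let $D=|g^*|^\gamma$, so that $\norm D_{1/\gamma}=1$. Since $|(Dg)^*|=|g^*|^{1+\gamma}$, we have $\norm{Dg}_r=1$. H\"older's inequality gives $\norm{D(g_\omega-g)}_r\le\norm{g_\omega-g}_1$. Hence, by \eqref{e:cluster} and subadditivity,
\begin{equation}\label{e:lower}
\avg_{\omega\in\Om_n}\norm{Dg_\omega}_r^r\ge\tfrac12(1-2^{-r}).
\end{equation}
On the other hand, the parallelogram law, H\"older's inequality and \eqref{e:upper} give
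\[ \avg_{\omega\in\Om_n}\norm{Dy_{i\omega}}_2^2=\frac1{|\Om_n|}\,\Ex_\sigma\Bigl\lVert D\sum_{\omega\in\Om_n}\sigma_\omega y_{i\omega}\Bigr\rVert_2^2\le C^2|\Om_n|^{-2\gamma}. \]
As $\frac1r=\frac12+\frac1{q'}$ and $\norm{h_\omega}_1\ge1$, it follows that
\[ \avg_{\omega\in\Om_n}\norm{Dg_\omega}_r^r\le\sum_{i=1}^N\avg_{\omega\in\Om_n}\norm{Dy_{i\omega}}_2^r\norm{z_{i\omega}}_{q'}^r\le NC^{2r}|\Om_n|^{-\gamma r}. \]
For large $n$ this contradicts \eqref{e:lower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:nc}]
For $E=L_p(\cM)$ with $p<\infty$, let $j$ and $j'$ be identity maps. If $E$ is a ${\rm C}^*$-algebra, and in particular if $E=L_\infty(\cM)$, use the von Neumann algebra $E^{**}$, with $p=\infty$ and the canonical maps $E\to E^{**}$ and $E^*\to L_1(E^{**})$.

An infinite-dimensional von Neumann algebra has a sequence of normal states with orthogonal supports. If $D_m\in L_1(\cM)$ are their densities, then
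\[ (\lambda_m)\mapsto\sum_m\lambda_mD_m^{1/p}\quad\text{and}\quad x\mapsto\bigl(\tr(xD_m^{1/p'})\bigr)_m \]
factor $\ell_p$ through $L_p(\cM)$. Here $D_m^0$ means the support projection, and the sum is a weak$^*$ sum when $p=\infty$. Finally, an infinite-dimensional separable ${\rm C}^*$-algebra contains $c_0$, which is complemented by Sobczyk's theorem. So Theorem~\ref{t:general} applies in every case.
\end{proof}

\section{A renorming that produces diagonals}\label{s:renorm}

We now show that the conclusion of Lemma~\ref{l:corner} can be achieved, with a uniform bound on $d$, for \emph{any} finite set of operators on \emph{any} space $X$, provided that we may choose the ambient space.

There are two ingredients. The first is that a tensor with product zero over a matrix algebra is a sum of elementary tensors with product zero; compare \cite{BGS}. The second is a norm in which averages of such elementary tensors are small. It is modelled on the use of random signs and transversal partitions in the constructions of spaces without the approximation property by A. M. Davie \cite{Dav} and A. Szankowski \cite{Sza}.

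\begin{prop}\label{p:renorm}
Let $2<q\le\infty$, let $T_1,\dots,T_k$ be contractions on a Banach space $X$, and let $\eps>0$. Then there are an integer $M$, a complemented subspace $F$ of $\ell_q^M(X)$, and $d\in\cD(X,F)$ such that
\[ \pi(d)=I_X,\qquad\norm d\le2,\qquad\norm{T_l\cdot d-d\cdot T_l}\le\eps\quad(1\le l\le k). \]
\end{prop}

No bound is claimed for the norm of the projection onto $F$.

\begin{proof}
Let $Y=X\oplus_1X$, with coordinate projections $u,u':Y\to X$ and corresponding inclusions $v,v':X\to Y$. Put $r=k+3$, and define contractions $c_1,\dots,c_r:Y\to X$ by
\[ c_1=u,\qquad c_2=u',\qquad c_3=u+u',\qquad c_{3+l}=T_lu+u'. \]
For $T=T_l$, expanding the right-hand side verifies the following identity in $\cD(X,Y)$:
\begin{equation}\label{e:four}
\begin{split}
Tu\otimes v-u\otimes vT={}&c_{3+l}\otimes(v-v'T)+c_3\otimes(v'-v)T\\
&+(T-I)c_1\otimes v'T+c_2\otimes v(T-I).
\end{split}
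\end{equation}
Each of the four terms has the form $R\cdot(c_t\otimes y)$, where $R\in\B(X)$, $c_ty=0$ and $\norm R\norm y\le2$.

Let $m$ be a large integer and $\Lambda=\{1,\dots,m\}^r$. A \emph{$t$-line} is a set of $m$ points of $\Lambda$ that differ only in the $t$th coordinate. For $x=(x_i)\in Y^\Lambda$ put
\[ N_t(x)=\Bigl(\sum_{\text{$t$-lines }L}\Ex_\sigma\Bigl\lVert\sum_{i\in L}\sigma_ic_tx_i\Bigr\rVert^q\Bigr)^{1/q},\qquad
\norm x_F=\Bigl(N_1(x)^q+r^{-q}\sum_{t=2}^rN_t(x)^q\Bigr)^{1/q}, \]
with the usual maxima when $q=\infty$. Let $F$ be $Y^\Lambda$ with this norm. Suitable positive multiples of the vectors $\sum_{i\in L}\sigma_ic_tx_i$, indexed by $(t,L,\sigma)$, are the coordinates of an isometry $F\to\ell_q^M(X)$. Every $ux_i$ and $u'x_i$ is a fixed scalar linear combination of these coordinates. Hence $\norm\cdot_F$ is equivalent to the product norm, and the isometry has a bounded left inverse. Its range is therefore complemented.

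For $c:Y\to X$, let $c^{(i)}:F\to X$ be the map $x\mapsto cx_i$. For $y:X\to Y$, let $y^{(i)}:X\to F$ be $y$ followed by the inclusion of the $i$th coordinate. Then
\[ \Phi(c\otimes y)=\avg_{i\in\Lambda}c^{(i)}\otimes y^{(i)} \]
defines a $\B(X)$-bimodule map $\cD(X,Y)\to\cD(X,F)$ with $\pi\Phi=\pi$. Put $d=\Phi(u\otimes v)$, so that $\pi(d)=I_X$. Since $\norm{ux_i}\le N_1(x)$ we have $\norm{u^{(i)}}\le1$, while $\norm{v^{(i)}}\le1+(r-1)/r$. Thus $\norm d\le2$.

Suppose that $c_ty=0$, and let $L$ be a $t$-line. Then
\[ \sum_{i\in L}c_t^{(i)}\otimes y^{(i)}=\Ex_\sigma\,A_\sigma\otimes B_\sigma,\quad\text{where}\quad A_\sigma=\sum_{i\in L}\sigma_ic_t^{(i)},\quad B_\sigma=\sum_{i\in L}\sigma_iy^{(i)}. \]
Averaging over a second set of signs $\tau$, we have $A_\sigma x=\Ex_\tau\bigl[(\sum_{i\in L}\sigma_i\tau_i)A_\tau x\bigr]$. By Cauchy--Schwarz,
\[ \norm{A_\sigma x}\le m^{1/2}\bigl(\Ex_\tau\norm{A_\tau x}^2\bigr)^{1/2}\le m^{1/2}N_t(x)\le rm^{1/2}\norm x_F. \]
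For $\xi\in X$ we have $N_t(B_\sigma\xi)=0$, because $c_ty=0$. If $s\ne t$ then each $s$-line meets $L$ at most once, so $N_s(B_\sigma\xi)=m^{1/q}\norm{c_sy\xi}$. Hence $\norm{B_\sigma}\le2m^{1/q}\norm y$. The $t$-lines partition $\Lambda$ into sets of size $m$, and so
\[ \norm{\Phi(c_t\otimes y)}\le2r\,m^{1/q-1/2}\norm y. \]
Applying $\Phi$ to \eqref{e:four} gives $\norm{T_l\cdot d-d\cdot T_l}\le16r\,m^{1/q-1/2}$, which is at most $\eps$ for large $m$.
\end{proof}

\begin{cor}[A criterion for amenability]\label{c:criterion}
Let $2<q\le\infty$. Suppose there is a constant $C$ such that, for every $M$, every complemented subspace of $\ell_q^M(E)$ factors through $E$ with constant $C$. Then $\B(E)$ is amenable.
\end{cor}

\begin{proof}
Given finitely many contractions on $E$ and $\eps>0$, apply Proposition~\ref{p:renorm} with $X=E$. Factor $F$ through $E$ by $\iota$ and $\rho$. Then $a\otimes b\mapsto a\rho\otimes\iota b$ is a bimodule map $\cD(E,F)\to\B(E)\widehat\otimes\B(E)$ that preserves $\pi$ and has norm at most $C$. The images of the tensors $d$ form an approximate diagonal bounded by $2C$.
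\end{proof}

To satisfy the criterion we take a sum of all spaces in a suitable class, in the manner of W. B. Johnson's universal spaces \cite{WBJ}.

\begin{prop}\label{p:sum}
Let $2<q<\infty$ and let $\kappa$ be an infinite cardinal. Let $\cC$ be a class of Banach spaces of density at most $\kappa$ which is closed under isometry, complemented subspaces, and $\ell_q$-sums of at most $\kappa$ members. Let $E=(\bigoplus_{\gamma\in\Gamma}X_\gamma)_{\ell_q}$, where each $X_\gamma$ belongs to $\cC$ and each isometry type in $\cC$ occurs exactly $2^\kappa$ times. Then $\B(E)$ is amenable.
\end{prop}

\begin{proof}
A space of density at most $\kappa$ is determined by a seminorm on a vector space of dimension $\kappa$ over $\mathbb Q(i)$. So there are at most $2^\kappa$ isometry types, and $|\Gamma|=2^\kappa$. Each $\ell_q^M(E)$ is isometric to $E$. By Corollary~\ref{c:criterion}, it suffices to show that the range of any bounded projection $Q$ on $E$ factors through $E$ with constant $1$.

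Let $e_\gamma$ be the coordinate projection onto $X_\gamma$. Join $\gamma$ to $\gamma'$ if $e_{\gamma'}Qe_\gamma\ne0$ or $e_\gamma Qe_{\gamma'}\ne0$. Every vector in $E$ or in $E^*=(\bigoplus X_\gamma^*)_{\ell_{q'}}$ has countable support. Apply this to $Qx$ and to $fe_\gamma Q$, where $x$ runs through a dense subset of $X_\gamma$ and $f$ through a separating subset of $X_\gamma^*$, both of cardinality at most $\kappa$. It follows that each $\gamma$ has at most $\kappa$ neighbours.

The connected components of this graph therefore have cardinality at most $\kappa$. They decompose $E$ as an $\ell_q$-sum of at most $2^\kappa$ subspaces $E_j\in\cC$, each invariant under $Q$. Then $QE$ is the $\ell_q$-sum of the spaces $QE_j$, which all belong to $\cC$. So $QE$ is isometric to the sum of a subfamily of $(X_\gamma)$, and such a sum is $1$-complemented in $E$.
\end{proof}

For separable ambient spaces we use the following substitute, which is proved in the appendix.

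\begin{prop}\label{p:separable}
Suppose that $X^*$ is separable and has the approximation property. Then there are a separable space $E$ and a constant $C$ such that $X$ factors through $E$, and every complemented subspace of every $\ell_\infty^M(E)$ factors through $E$ with constant $C$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t:univ}]
For (a), let $\kappa$ be the larger of $\aleph_0$ and the density of $X$. Apply Proposition~\ref{p:sum} to the class of all Banach spaces of density at most $\kappa$; the resulting space has density $2^\kappa$. For (b), combine Proposition~\ref{p:separable} with the case $q=\infty$ of Corollary~\ref{c:criterion}.
\end{proof}

\section{Further examples and remarks}

\begin{eg}
By theorems of Bessaga--Pe{\l}czy\'nski and Kadec--Pe{\l}czy\'nski (see \cite{AK}), Theorem~\ref{t:l1} applies to every separable space whose dual contains $c_0$, and to every non-reflexive subspace of $L_1$. This includes the Hardy space $H^1$ and all infinite-dimensional subspaces of $\ell_1$. By \cite{CDW}, it also applies to the Lipschitz-free space over any infinite separable metric space.
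\end{eg}

\begin{eg}
Let $1<p<\infty$, and let $E$ be an infinite-dimensional complemented subspace of some $L_p(\cM)$. For $p\geq 2$, \cite[Theorem 0.2]{RX} says that $E$ is isomorphic to a Hilbert space or contains a complemented copy of $\ell_p$. The same dichotomy follows for $p<2$ by duality. So $\B(E)$ is non-amenable, by the Hilbertian case and Theorem~\ref{t:general}.

The word ``complemented'' cannot be omitted. For $2<q<\infty$, Proposition~\ref{p:sum} applies to the class of spaces isometric to subspaces of $\ell_q$, and gives an infinite-dimensional subspace $E$ of $\ell_q(\Gamma)$ with $\B(E)$ amenable.
\end{eg}

\begin{rem}\label{r:DN}
Apply Proposition~\ref{p:sum} to the class of separable reflexive spaces with the approximation property. The resulting space $E$ is reflexive, has the approximation property and is isomorphic to its square, yet $\B(E)$ is amenable. This contradicts \cite[Corollary 3.4]{DN}.

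That corollary rests on \cite[Theorem 2.5 and Corollary 2.6]{DN}, according to which amenability of $A^{**}$, for Arens regular $A$, passes to every closed subalgebra containing $A$ as an ideal. The assertion already fails for $A=c_0$. It would make every closed subalgebra of $\ell_\infty/c_0$ amenable, whereas $\ell_\infty/c_0$ contains the disc algebra.
\end{rem}

Taking $X=A^\#$ in Theorem~\ref{t:univ}(a) shows that every Banach algebra $A$ embeds isometrically in an amenable algebra of the form $\B(E)$.

Two questions are left open. We do not know whether the approximation property can be removed from Theorem~\ref{t:univ}(b). Nor do we know whether $C[0,1]$, which contains $\ell_1$ but has no complemented copy of it, is complemented in a separable space $E$ with $\B(E)$ amenable.

\appendix
\section{Proof of Proposition~\ref{p:separable}}

We adapt the construction of universal spaces with upper estimates in \cite{FOSZ}. What we need in addition is a factorization constant that does not depend on the norm of the given projection.

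We abbreviate ``finite-dimensional decomposition'' to FDD. An FDD is \emph{bimonotone} if all its interval projections are contractive. Let $V$ be a space with a normalized $1$-unconditional basis $(v_n)$, and let $Z$ be a space with an FDD. A \emph{chain} in $Z$ consists of positive integers $k_1<\dots<k_l$ and finitely supported vectors $z_1,\dots,z_l$, with $z_i$ supported in $[k_i,k_{i+1})$, where $k_{l+1}=\infty$. Its \emph{sum} is $\sum_iz_i$, and its \emph{weight} is $\norm{\sum_i\norm{z_i}v_{k_i}}_V$. We call $Z$ \emph{$C$-dominated} if its FDD is bimonotone and the sum of every chain has norm at most $C$ times its weight.

We quote two results.

\begin{itemize}
\item[(i)] If $X^*$ is separable, then $V$ can be chosen so that $X$ is isomorphic to a subspace of a $C$-dominated space for some $C$, and so that the following hold: $(v_n)$ is weakly null; $V$ is itself $C_V$-dominated for some $C_V$; and $\norm{\sum\lambda_iv_{k_i}}\le\norm{\sum\lambda_iv_{l_i}}$ for strictly increasing sequences with $k_i\le l_i$.

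\item[(ii)] There is a space $W$ with a bimonotone FDD $(W_n)$ that has the following property. For every space $Y$ with a bimonotone FDD $(Y_k)$, there are $n_1<n_2<\cdots$ and operators $J:Y\to W$ and $J':W\to Y$ such that $J'J=I_Y$, $\norm J\le2$, $\norm{J'}\le1$, $JY_k=W_{n_k}$, and $J'$ vanishes on every other $W_n$.
\end{itemize}

Statement (i) is \cite[Theorem 1.3]{FOSZ}, with $V$ a Tsirelson space $T_{\alpha,c}$; for the properties of these spaces see \cite{OSZ}. In those papers $k_i$ is the minimum of the support of $z_i$, which makes no difference because $(v_n)$ is block stable. The complex case follows by complexifying the target space and replacing a real-linear embedding $e$ by $x\mapsto e(x)-ie(ix)$. Bimonotonicity is arranged by renorming.

Statement (ii) is G. Schechtman's construction \cite{Sch}, which works over either field. One indexes the $W_n$ by a countable tree whose branches carry all bimonotone FDDs up to $2$-equivalence, and takes the supremum of the branch norms. The $n_k$ can be made to exceed any prescribed sequence: apply the statement to $Y\oplus_\infty c_0$, with unit vectors of $c_0$ inserted between the $Y_k$.

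Fix $V$ as in (i). Let $E$ be the completion of the linear span of the $W_n$ under the gauge of the convex hull of the sums of chains in $W$ of weight at most $1$. Writing $w(n)$ for the $n$th coordinate of $w$, we have $\max_n\norm{w(n)}_W\le\norm w_E\le\norm w_W$. Interval projections do not increase weights, so $(W_n)$ is a bimonotone FDD for $E$.

\begin{lem}\label{l:dominated}
$E$ is $2C_V$-dominated, and hence so is every $\ell_\infty^M(E)$.
\end{lem}

\begin{proof}
Let $(l_j,z_j)_j$ be a chain in $E$, and let $\lambda_j>\norm{z_j}_E$. Then $z_j/\lambda_j$ is a convex combination of sums of chains in $W$ of weight at most $1$. Project each of these chains onto $[l_j,l_{j+1})$, delete the zero terms, and raise the first index to $l_j$ if it is smaller. All its indices now lie in $[l_j,l_{j+1})$, and its weight is at most $2$.

Choose one such chain for each $j$, multiply it by $\lambda_j$, and concatenate. Since $V$ is $C_V$-dominated, the result has weight at most $2C_V\norm{\sum_j\lambda_jv_{l_j}}$. As $\sum_jz_j$ is a convex combination of the sums of these concatenations, the first claim follows. The second follows coordinatewise, using the FDD $(W_n^M)_n$.
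\end{proof}

In a $C$-dominated space every normalized block sequence is dominated by a subsequence of $(v_n)$, and so is weakly null. The FDD is therefore shrinking: the adjoints of its partial sum projections $\Pi_n$ converge strongly to the identity.

\begin{lem}\label{l:factor}
Let $F\ne0$ be a subspace of a $C$-dominated space $Z$. Suppose that there are finite-rank operators $R_n$ on $F$ with $R_n^*\to I_{F^*}$ strongly. Then $F$ factors through $E$ with constant $4(2C+1)$.
\end{lem}

\begin{proof}
The operators $R_n-\Pi_n|_F:F\to Z$ are compact, and their adjoints tend strongly to zero. Such a sequence is weakly null in the space of compact operators \cite[Corollary 3]{Kal}. By Mazur's theorem there are integers $0=m_0<m_1<\cdots$, and convex combinations $s_k$ of the $R_n$ and $u_k$ of the $\Pi_n$, taken over $m_{k-1}<n\le m_k$, such that $\norm{s_k-u_k|_F}\le4^{-k-2}$. In particular $s_kx\to x$ for $x\in F$.

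Put $s_0=u_0=0$ and $m_{-1}=0$, and define
\[ t_k=s_k-s_{k-1}:F\to F,\qquad\theta_k=(u_k-u_{k-1})|_F:F\to Z. \]
Then $\norm{t_k-\theta_k}\le4^{-k}$, and the range of $\theta_k$ is supported in $(m_{k-2},m_k]$. Choose a proper finite-codimensional subspace $F_k\subset F$ on which $t_k$ and $\theta_k$ vanish. Regard both maps as defined on $Y_k=F/F_k$, with the quotient norm. Let $Y$ be the completion of the finitely supported sequences $(y_k)$, $y_k\in Y_k$, in the norm
\[ \norm{(y_k)}_Y=\max\Bigl\{\sup_k2^{-k}\norm{y_k},\ \sup_{a\le b}\Bigl\lVert\sum_{k=a}^b\theta_ky_k\Bigr\rVert_Z\Bigr\}. \]
Then $(Y_k)$ is a bimonotone FDD for $Y$. Since $\sum_{k=a}^b\theta_kx=u_bx-u_{a-1}x$ and $u_kx\to x$, the series $Ux=\sum_k(x+F_k)$ converges in $Y$ for each $x\in F$, and $\norm U\le2$. Take $J$ and $J'$ from (ii), with $n_k\ge m_k$. Then $JU$ has norm at most $4$ as a map $F\to E$.

For finitely supported $w$, write $J'w=(y_k)$ and put $\rho w=\sum_kt_ky_k\in F$. We claim that $\norm{\rho w}\le(2C+1)\norm w_E$. It suffices to show that $\norm{\rho w}\le 2C+1$ when $w$ is the sum of a chain $(k_i,w_i)_i$ in $W$ of weight at most $1$. In this case every $\norm{w_i}_W\le1$, so $\norm{y_k}\le2^k$ and
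\[ \Bigl\lVert\sum_k(t_k-\theta_k)y_k\Bigr\rVert\le1. \]

Discard those $i$ for which $\{k:k_i\le n_k<k_{i+1}\}$ is empty, renumber, and write the remaining sets as intervals $[a_i,b_i]$. Put $z_i=\sum_{k=a_i}^{b_i}\theta_ky_k$ and $l_i=m_{a_i-2}+1$. Then $\norm{z_i}\le\norm{J'w_i}_Y\le\norm{w_i}_W$, and $z_i$ is supported in $[l_i,m_{b_i}]$. Since $a_{i+2}\ge b_i+2$, we have $m_{b_i}<l_{i+2}$. So the pairs $(l_i,z_i)$ with $i$ even form a chain in $Z$, as do those with $i$ odd.

Moreover $l_i\le k_i$. This is clear if $a_i=1$, and otherwise $l_i\le m_{a_i-1}\le n_{a_i-1}<k_i$. By the last property in (i), both chains have weight at most $1$. Hence $\norm{\sum_k\theta_ky_k}\le2C$, which proves the claim.

Thus $\rho$ extends to $E$, and $\rho JUx=\lim_ks_kx=x$ for every $x\in F$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:separable}]
A separable dual space with the approximation property has the metric approximation property, and the approximating operators can be taken to be adjoints \cite[\S3]{Cas}. So, by (i) and Lemma~\ref{l:factor}, $X$ factors through $E$.

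Let $Q$ be any bounded projection of $Z=\ell_\infty^M(E)$ onto a non-zero subspace $F$. By Lemma~\ref{l:dominated}, $Z$ is $2C_V$-dominated. Its FDD is shrinking, so the operators $R_n=Q\Pi_n|_F$ satisfy $R_n^*\to I_{F^*}$ strongly. By Lemma~\ref{l:factor}, $F$ factors through $E$ with constant $4(4C_V+1)$, which depends on neither $M$ nor $Q$.
\end{proof}

\end{document}
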